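# A classification of smooth embeddings of all closed connected 4-manifolds in 7-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a closed connected smooth 4-manifold, orientable or not. We determine the set $E^7(N)$ of isotopy classes of smooth embeddings $N\to\mathbb R^7$, together with the action of $E^7(S^4)\cong\mathbb Z_{12}$ on it. For orientable $N$, an embedding determines a spin$^c$ structure $s$ with $c_1(s)^2=\sigma(N)$. The embeddings with given $s$ correspond to the orbits of a linear action of $H^1(N;\mathbb Z)$ on an explicit abelian group. For non-orientable $N$ there is a mod 4 analogue. Earlier classifications required $N$ to be orientable with torsion free $H_1$, and in general contained an indeterminacy. The proof reduces modified surgery to the spin bordism of $K(\pi,4)$, where $\pi$ is the third homotopy group of the complement.

## 1. Introduction and main results

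This paper classifies, up to isotopy, the embeddings in $\mathbb R^7$ of *an arbitrary closed connected 4-manifold $N$*. Manifolds, embeddings and isotopies are smooth. If $N$ is orientable, we fix an orientation. Integer coefficients are omitted, and a superscript $w$ means twisting by the orientation character of $N$. Put
$$H:=H_1(N;\mathbb Z^w),\qquad (A,\widehat A):=\begin{cases}(\mathbb Z,\mathbb Z)&N\text{ orientable},\\ (\mathbb Z_2,\mathbb Z_4)&N\text{ non-orientable}.\end{cases}$$
Let $\mathfrak P:H^2(\,\cdot\,;A)\to H^4(\,\cdot\,;\widehat A)$ be the cup square in the first case and the Pontryagin square in the second. The answer is stated in the following terms.

*The set $S(N)$.* Let $\nu$ be the normal bundle of a fixed immersion $N\to\mathbb R^7$, with sphere bundle $\nu:E\to N$. Let $S(N)$ be the set of classes $s\in H^2(E;A)$ equal to 1 on the fibre, and put
$$u(s):=\nu_!\mathfrak P(s)\in H^2(N;\widehat A^w).$$
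By the Gysin sequence, $S(N)$ is a torsor over $H^2(N;A)$ if $\overline w_3(N)=0$, and is empty otherwise. We have $u(s+x)=u(s)+2x$, and $u(s)$ reduces mod 2 to the Wu class $w_2(\nu)=v_2(N)$. For orientable $N$, the set $S(N)$ is the set of spin$^c$ structures, and $u=c_1$.

*The group $\pi$.* Fix $s\in S(N)$. Represent $u(s)$ by a cellular cocycle $\widehat u:C_2(N;\mathbb Z^w)\to\widehat A$, and put
$$\pi:=\frac{Z_1(N;\mathbb Z^w)\oplus\widehat A}{\{(\partial c,\widehat u(c))\ :\ c\in C_2(N;\mathbb Z^w)\}},\qquad h:=(0,1)\in\pi .$$
Thus $\pi/\langle h\rangle=H$. For orientable $N$, the group $\pi$ is $H_1$ of the circle bundle with Euler class $u(s)$, and $h$ is the class of the fibre.

*The group $\Gamma$.* For an abelian group $G$ let $P(G)$ be the abelian group with generators $[x]$, $x\in G$, and relations saying that
$$x\cdot y:=[x+y]-[x]-[y]$$
is bilinear (cf. [Pa68]). Let $\Gamma=\Gamma(s)$ be the quotient of $P(\pi)$ by the relations
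$$[h-x]=[x]\quad(x\in\pi),\qquad 12\,h\cdot h=0 .$$
The first family is equivalent to $[h]=0$ together with $x\cdot x=2[x]+h\cdot x$. Note that $[nh]=\binom n2h\cdot h$ in $\Gamma$.

*The transformations $\tau_j$.* A class $y\in H^1(N;A)$ gives a homomorphism $y:\pi\to H\to A$. The automorphism $\alpha_y(x):=x+2y(x)h$ of $\pi$ fixes $h$, so it acts on $\Gamma$. Choose $y_1,\dots,y_r\in H^1(N;A)$ giving a basis of $\operatorname{Hom}(H,A)$, and $e_k\in\pi$ with $y_j(e_k)=\delta_{jk}$. Put $\omega:=0$ for orientable $N$, and
$$\omega(y,y'):=\langle y^3y'+y^2y'^2+yy'^3,[N]\rangle\in\mathbb Z_2$$
for non-orientable $N$. Define $\tau_j:\Gamma\to\Gamma$ by
$$\tau_j(\xi):=\alpha_{y_j}\xi+\sum_{k>j}\omega(y_j,y_k)\,2h\cdot e_k .$$

**Classification Theorem 1.1.** *Let $N$ be a closed connected 4-manifold. The refined Boéchat–Haefliger invariant*
$$\varkappa:E^7(N)\to S(N),$$
*defined below, is surjective if $N$ is non-orientable. If $N$ is orientable, its image is $\{s: u(s)^2=\sigma(N)\}$. For every $s$ in the image there is a bijection*
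$$\varkappa^{-1}(s)\longrightarrow\Gamma(s)/\langle\tau_1,\dots,\tau_r\rangle$$
*onto the set of orbits of the group generated by the $\tau_j$. In particular, for orientable $N$*
$$E^7(N)\ \cong\bigsqcup_{c_1(s)^2=\sigma(N)}\Gamma(s)/H^1(N),\qquad\text{where $y$ acts by }\alpha_y .$$

**Corollary 1.2.** (a) *Let $N$ be orientable with $H_1(N)\cong\mathbb Z^r$. Then $E^7(N)$ is the set of equivalence classes of quadruples $(u,l,b,k)$, where*

- *$u\in H^2(N)$ is characteristic, $u^2=\sigma(N)$, and $d\ge0$ denotes the divisibility of $u$;*
- *$l$ is a symmetric integer $r\times r$ matrix, and $b\in\mathbb Z_d^r$;*
- *$k\in\mathbb Z_m$, where $m:=\gcd(12,\,d/\gcd(d,2))$.*

*The equivalence is*
$$(u,l,b,k)\sim\Big(u,\ l,\ b+2ln,\ k+2b^Tn+2n^Tln-\sum_il_{ii}n_i\Big),\qquad n\in\mathbb Z^r .$$

(b) *A rational homology 4-sphere with $H_1\cong\mathbb Z_q$, $q$ odd, has exactly $12q^3$ isotopy classes of embeddings in $\mathbb R^7$.*

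(c) *The non-orientable $S^3$-bundle over $S^1$ has exactly two, and $\mathbb RP^2\times S^2$ has exactly five.*

The image of $\varkappa$ is essentially known from the work on existence of embeddings [BH70, Fa94]. The description of the fibres was known in the following cases.

- Haefliger treated $N=S^4$ [Ha66].
- For $H_1(N)=0$, Boéchat and Haefliger classified embeddings modulo knots [BH70]. Crowley and Skopenkov classified them up to isotopy [CS11], after partial results in [Sk10]. The main theorem of [CS11] is the case $r=0$ of Corollary 1.2(a).
- For orientable $N$ with torsion free $H_1$, Crowley and Skopenkov classified embeddings modulo knots [CS21]. In [CS22] they gave an isotopy classification with an indeterminacy, coming from a homomorphism $\theta_{u,l,b}$ which is not computed in general. That classification is complete when $H_2(N)=0$, or when $\sigma(N)$ is divisible neither by 64 nor by 9.

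Theorem 1.1 removes the indeterminacy, the torsion hypothesis and the orientability hypothesis. We know of no earlier classification, even modulo knots, for non-orientable $N$ or for $H_1(N)$ with torsion.

The group $E^7(S^4)\cong\mathbb Z_{12}$ of knots acts on $E^7(N)$ by embedded connected sum.

**Addendum 1.3.** *There is a generator $g_1$ of $E^7(S^4)$ such that, for all $N$ and $f$, we have $\varkappa(f\#g_1)=\varkappa(f)$, and the map $f\mapsto f\#g_1$ corresponds to $\xi\mapsto\xi+h\cdot h$.*

*Definition of $\varkappa$.* Let $f:N\to\mathbb R^7\subset S^7$ be an embedding with normal bundle $\nu_f$. Let $C_f$ be the closure of the complement in $S^7$ of a tubular neighbourhood of $f(N)$. Then $C_f$ is simply connected, and $H_2(C_f)\cong A$ is generated by a meridian. Let $z_f\in H^2(C_f;A)$ be the class equal to 1 on the meridian.

The total spaces of $\nu$ and $\nu_f$ inherit orientations and spin structures from $\mathbb R^7$. Call a bundle isomorphism *spin* if it preserves both. Let $N_0$ be $N$ minus an open ball; it is homotopy equivalent to a 3-complex. The two bundles have the same $w_1$ and $w_2$, and $\pi_2(SO_3)=0$. So there is a spin isomorphism $\nu\to\nu_f$ over $N_0$, and any two are homotopic over the 2-skeleton. Define $\varkappa(f)$ to be the pull-back of $z_f$ to $H^2(E|_{N_0};A)=H^2(E;A)$.

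For orientable $N$, the class $u(\varkappa(f))$ is, up to sign, Poincaré dual to the invariant of [BH70, CS11].

**Corollary 1.4.** (a) *In Corollary 1.2(a), the orbit of $(u,l,b,k)$ under knots has cardinality*
$$\gcd\Big(m,\ \big\{2b^Tn-\textstyle\sum_il_{ii}n_i\ :\ n\in\mathbb Z^r,\ 2ln\equiv0\bmod d\big\}\Big).$$

(b) *If $N$ embeds in $\mathbb R^7$, then knots act freely on $E^7(N)$ if and only if $N$ is a rational homology sphere.*

*Proof of Corollaries 1.2 and 1.4.* In the situation of 1.2(a) we have $\pi=\mathbb Z_dh\oplus\mathbb Z^r$. Each element of $\Gamma$ is uniquely written as
$$\sum_il_{ii}[e_i]+\sum_{i<j}l_{ij}\,e_i\cdot e_j+\sum_ib_i\,h\cdot e_i+k\,h\cdot h .$$
The order of $h\cdot h$ is $\gcd(12,d,\binom d2)=m$. Substituting $e_i+2n_ih$ for $e_i$ gives 1.2(a). Then 1.4(a) follows from Addendum 1.3.

Next we prove 1.4(b). For a rational homology sphere, $h$ has infinite order, so there is $\chi:\pi\to\mathbb Q$ with $\chi(h)=1$. The rule $[x]\mapsto(\chi(x)^2-\chi(x))/24$ defines a homomorphism $\Gamma\to\mathbb Q/\mathbb Z$ sending $h\cdot h$ to $1/12$. Since $r=0$, the action is free. In the remaining cases it is not free:

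- If $N$ is non-orientable, then $4h=0$, so $2h\cdot h=0$.
- If $N$ is orientable and $r>0$, then $\tau_1(h\cdot e_1)=h\cdot e_1+2h\cdot h$.
- If $N$ is orientable and $b_2>0$, then by [Do87] and the classification of indefinite forms the intersection form is diagonal, or is even with a hyperbolic summand. Take $s$ with $u(s)$ equal modulo torsion to $(1,\dots,1)$ or to $(2,\sigma/4,0,\dots,0)$, respectively. Then $2h=0$, so $h\cdot h=0$.

In 1.2(b) there are $q$ structures $s$. For each of them $\pi=\langle e,h\mid qe=jh\rangle$ for some $j$. The group $\Gamma/\langle h\cdot h\rangle$ has generators $[e]$ and $h\cdot e$, with relations $q\,h\cdot e=0$, $2q[e]=j\,h\cdot e$ and $q^2[e]=0$. Its order is $q^2$, so $|\Gamma|=12q^2$.

In 1.2(c) we have $H=0$. Hence $|\Gamma|=2$ if $\pi=\mathbb Z_4$, and $|\Gamma|=1$ otherwise. The $S^3$-bundle has one structure, with $u=0$. For $\mathbb RP^2\times S^2$ there are four, with $u=2x$ for $x\in H^2(N;\mathbb Z_2)$. Only for $x=0$ does $u$ vanish on $H_2(N;\mathbb Z^w)$. ∎

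### The general Knotting Problem

This paragraph is background only. For $2m\ge3n+4$, embeddings of an $n$-manifold in $\mathbb R^m$ are governed by the Haefliger–Weber deleted product invariant. For 4-manifolds this range is $m\ge8$, and $m=7$ is the only case outside it with codimension at least three. The existence problem for $m=7$ was solved in [BH70, Do87, Fa94]. Theorem 1.1 solves the corresponding isotopy problem for closed connected manifolds. See [CS21, §1] for further history.

## 2. An overview of the proof

This section describes the strategy, states the preparatory results, and defines the main invariant. It then derives Theorem 1.1 from results proved in §§3–4.

### A general strategy

Following [Kr99, CS11], we join the complements of two embeddings by a spin bordism carrying a 2-dimensional cohomology class, and try to turn it into an $h$-cobordism.

The new step is to close this bordism up to an 8-manifold $X$ with a class $a\in H^4(X;\pi)$. The bordism class of $(X,a)$ is the whole obstruction, whether or not there is torsion. It depends on two choices: the identification of the normal bundles, and the extension of the 2-dimensional class. The Framing Theorem and the Twisting Theorem compute this dependence.

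### Preparatory results

Write $\Omega_*$ for spin bordism and $p$ for the spin class $p_1/2$. Recall that $pv\equiv v^2\bmod2$ for $v\in H^4(X)$ on a closed spin 8-manifold $X$ [CS11, Lemma 2.11]. For $a\in H^4(X;G)$ let $[X,a]\in\widetilde\Omega_8(K(G,4))$ be the class of $(X,a)$ minus that of $(X,0)$.

**Lemma 2.1.** *For finitely generated $G$ there is a natural isomorphism $\widetilde\Omega_8(K(G,4))\cong P(G)$ under which*
$$[X,a+a']=[X,a]+[X,a']+\langle a\cdot a'\rangle,\tag{1}$$
$$[X,v\otimes x]=(pv)[x]+\tfrac12(v^2-pv)\,x\cdot x\qquad(v\in H^4(X),\ x\in G).\tag{2}$$
*Here $\langle a\cdot a'\rangle$ is the image of $\langle a\cup a',[X]\rangle\in G\otimes G$ under $x\otimes y\mapsto x\cdot y$.*

Let $K:=K(A,2)$, taken to be a topological abelian group, and let $K_1:=K(A,1)$. Recall that $H_3(K)=0$ and that $\mathfrak P:H_4(K)\to\widehat A$ is an isomorphism. Denote the fundamental classes of $K$ and $K_1$ by $z$ and $y$.

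**Lemma 2.2.** (a) *We have $\Omega_7(K)=0$. The group $\Omega_6(K)$ is detected by $z^3$ and $pz$ if $A=\mathbb Z$, and by $z^3$ if $A=\mathbb Z_2$.*

(b) *The group $\Omega_6(K\times K_1,K\times*)$ is zero if $A=\mathbb Z$, and is detected by $yz\,\mathrm{Sq}^1z$ if $A=\mathbb Z_2$.*

(c) *For a closed spin 8-manifold $V$ and $z\in H^2(V;A)$, the class $[V,\mathfrak P(z)]\in P(\widehat A)$ lies in the subgroup generated by $[1]$ and $12(1\cdot1)$.*

From now on fix $s\in S(N)$. Regluing $\nu$ over a 4-ball by $k\in\pi_3(SO_3)=\mathbb Z$ does not change $H^2(E;A)$. It changes $\langle s^3,[E]\rangle\in A$ by $\pm k$, because for $k=1$ it is the fibre sum with the twistor bundle $\mathbb CP^3\to S^4$. We reglue so that $s^3=0$, and keep the notation $\nu,E$. The disc bundle $D\nu$ is a spin 7-manifold. Fix a map $z:E\to K$ representing $s$.

A *marked embedding* is a pair $(F,\zeta)$, often written just $F$. Here $F:D\nu\to S^7$ is an embedding preserving orientation and spin structure. The map $\zeta:C\to K$ is defined on the closure $C$ of the complement, and equals $z$ on $\partial C=E$. We call the pair a *marking* of $F|_N$.

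**Agreement Lemma 2.3.** (a) *An embedding $f$ has a marking if and only if $\varkappa(f)=s$.*

(b) *A marked embedding exists if and only if $N$ is non-orientable or $u(s)^2=\sigma(N)$.*

Define $T:=D\nu\cup_zK$.

**Lemma 2.4.** *We have $H_3(T)=0$ and $H_4(T)\cong\pi$. The generator $1\in H_4(K)$ maps to $h$. The map $H_4(T)\to H_4(T,K)\cong H$ is the projection, up to sign. Every marked embedding gives an isomorphism $\pi_3(C)\cong\pi$.*

*Proof.* The Thom isomorphism gives $H_i(T,K)\cong H_{i-3}(N;\mathbb Z^w)$. The boundary map $H_3(T,K)\to H_2(K)$ is bijective, so $H_3(T)=0$.

Let $T_1\subset T$ be the union of $K$ and the part of $D\nu$ over the 1-skeleton. Then $H_4(T_1)\cong Z_1(N;\mathbb Z^w)\oplus\widehat A$, and $H_4(T)$ is the cokernel of $C_2(N;\mathbb Z^w)\to H_4(T_1)$. The first component of this map is $\partial$. The second is the obstruction cocycle to extending $\mathfrak P$ from $K$ to $T$, so it represents $\pm\nu_!\mathfrak P(s)$. This identifies $H_4(T)$ with $\pi$.

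For a marked embedding the pair $(K,C)$ is 3-connected. The Hurewicz theorem and excision give
$$\pi_3(C)\cong\pi_4(K,C)\cong H_4(K,C)\cong H_4(T,S^7)\cong H_4(T).\qquad∎$$

The sign in Lemma 2.4 only exchanges $\alpha_y$ and $\alpha_{-y}$. It does not affect Theorem 1.1, and we suppress it.

### The definition of the difference invariant

A *bordism* between marked embeddings $F_0$ and $F_1$ consists of

- a compact spin 8-manifold $X^\circ$ whose boundary is two copies of $S^7$;
- a spin embedding $D\nu\times I\subset X^\circ$ restricting to $F_0$ and $F_1$;
- a map $\zeta:W\to K$ of the exterior $W$ of $D\nu\times I$, equal to $z$ on $E\times I$ and to $\zeta_k$ on $C_k$.

Thus $\partial W=C_0\cup(E\times I)\cup C_1$. Bordisms exist because $\Omega_7(K)=0$.

Cap off $X^\circ$ with two discs to get a closed manifold $X$. A bordism gives a map $X^\circ\to T$. Pulling back the identity class in $H^4(T;\pi)=\operatorname{Hom}(\pi,\pi)$, we obtain
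$$a\in H^4(X^\circ;\pi)=H^4(X;\pi).$$
Define $\eta(F_0,F_1)\in\Gamma$ to be the image of $[X,a]\in P(\pi)$.

*Independence of the bordism.* The manifolds $X$ and $X'$ built from two bordisms agree outside the exteriors $W$ and $W'$. Hence
$$[X,a]-[X',a']=[\,W\cup(-W'),\ \mathfrak P(\zeta)h\,].\tag{3}$$
This vanishes in $\Gamma$ by Lemma 2.2(c). ∎

Stacking bordisms forms the connected sum of the pairs $(X,a)$. Therefore
$$\eta(F_0,F_1)+\eta(F_1,F_2)=\eta(F_0,F_2).$$
An isotopy of marked embeddings gives $X=S^8$, and hence $\eta=0$.

We shall use the excision isomorphism $H_4(X)\cong H_4(W,C_0)$. By the proof of Lemma 2.4, the composition $\pi_4(W,C_0)\to H_4(X)\xrightarrow{a}\pi$ is the boundary map to $\pi_3(C_0)$.

### The outline of the proof

**Framing Theorem 2.5.** *Let $(F,\zeta)$ be a marked embedding.*

(a) *For every spin automorphism $\varphi$ of $\nu$ there is $\zeta'$ such that $\eta((F,\zeta),(F\varphi,\zeta'))=0$.*

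(b) *Every element of $\ker(P(\pi)\to\Gamma)$ equals $[X,a]$ for a bordism from $(F,\zeta)$ to some marking of the same embedding.*

**Isotopy Theorem 2.6.** *If $\eta(F_0,F_1)=0$, then $F_0|_N$ and $F_1|_N$ are isotopic.*

**Realization Theorem 2.7.** *For every $F_0$ and every $\xi\in\Gamma$ there is $F$ with $\eta(F_0,F)=\xi$.*

For a fixed embedding of $D\nu$, the homotopy classes rel $E$ of maps $\zeta$ form a torsor over $H^2(C,E;A)\cong H^1(N;A)$. Write $F^y$ for the result of acting on a marked embedding $F$ by $y\in H^1(N;A)$.

**Twisting Theorem 2.8.** (a) $\eta(F_0^y,F_1^y)=\alpha_y\eta(F_0,F_1)$.

(b) *Fix $F$ and put $\Theta(y):=\eta(F,F^y)$. If $2h=0$, then $\Theta=0$. Otherwise there are $\ell_y\in\pi$ and $\varepsilon_y\in\mathbb Z$ such that*
$$\Theta(y)=2h\cdot\ell_y+\varepsilon_y\,h\cdot h,\qquad\varepsilon_y\equiv y(\ell_y)\bmod 2,$$
$$y'(\ell_y)-y(\ell_{y'})=\begin{cases}\pm\langle u(s)yy',[N]\rangle&A=\mathbb Z,\\ \omega(y,y')&A=\mathbb Z_2.\end{cases}$$

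*Proof of the Classification Theorem 1.1.* The image of $\varkappa$ is given by Lemma 2.3. Let $s$ be in the image, and fix a marked embedding $F_0$. The map $F\mapsto\eta(F_0,F)$ is onto $\Gamma$ by Theorem 2.7. By Theorem 2.8(a), with $\Theta$ defined by $F_0$,
$$\eta(F_0,F^y)=\alpha_y\eta(F_0,F)+\Theta(y).$$
So $\xi\mapsto\alpha_y\xi+\Theta(y)$ is an action of $H^1(N;A)$ on $\Gamma$.

By uniqueness of tubular neighbourhoods, markings of isotopic embeddings differ by an isotopy, a spin automorphism of $\nu$ and a change of $\zeta$. By Theorem 2.5(a), their invariants lie in one orbit. Conversely, if $\eta(F_0,F')=\eta(F_0,F^y)$, then $F'|_N$ is isotopic to $F|_N$ by Theorem 2.6. Thus $\varkappa^{-1}(s)$ is in bijection with the set of orbits.

It remains to choose $F_0$ so that the action has the stated form. If $2h=0$, then the action and all the $\tau_j$ are trivial. So assume $2h\ne0$.

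First let $N$ be non-orientable. The kernel of $H^1(N;\mathbb Z_2)\to\operatorname{Hom}(H,\mathbb Z_2)$ is generated by $w_1$. We claim that $w_1$ acts trivially. For every $y$ we have
$$y^2w_1^2=\mathrm{Sq}^1(yw_1^2)=yw_1^3,\qquad y^3w_1=y^4=v_2y^2,$$
$$\langle v_2y^2,[N]\rangle=\langle z^2y^2,[E]\rangle=\langle\mathrm{Sq}^1(z^2y),[E]\rangle=0 .$$
So $\omega(y,w_1)=0$, and Theorem 2.8(b) gives $y(\ell_{w_1})=0$ for all $y$. Hence $\ell_{w_1}\in2\pi+\langle h\rangle$. As $4h=0$ and $2h\cdot h=0$, we get $\Theta(w_1)=0$. Also $\alpha_{w_1}=\mathrm{id}$, which proves the claim.

In both cases, therefore, the action is generated by $y_1,\dots,y_r$. Write
$$\ell_{y_j}=\sum_im_{ij}e_i+t_j,\qquad m_{ij}\in\mathbb Z,\quad y_i(t_j)=0\text{ for all }i.$$
Put $t_j':=t_j+\frac12(\varepsilon_{y_j}-m_{jj})h$ and
$$\xi_0:=\sum_im_{ii}[e_i]+\sum_{i<k}m_{ik}\,e_i\cdot e_k+\sum_ie_i\cdot t_i'.$$
Using $[e_j+2h]=[e_j]+2h\cdot e_j+h\cdot h$, we find
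$$\Theta(y_j)-(\alpha_{y_j}-1)\xi_0=\sum_{k>j}(m_{kj}-m_{jk})\,2h\cdot e_k.\tag{4}$$
Replace $F_0$ by $F_0'$ with $\eta(F_0,F_0')=-\xi_0$. Then $\Theta(y_j)$ is replaced by (4).

If $N$ is non-orientable, then $m_{kj}-m_{jk}\equiv\omega(y_j,y_k)\bmod 2$. If $N$ is orientable, then $m_{kj}-m_{jk}$ is a value of $u(s)$ on $H_2(N)$. Such a value annihilates $h$, so (4) vanishes. In both cases $y_j$ now acts by $\tau_j$. ∎

## 3. Further details for the proof

### Proof of Lemma 2.1

Put $B:=K(G,4)$. Then $\widetilde\Omega_8(B\times B)$ splits as two copies of $\widetilde\Omega_8(B)$ plus $\widetilde\Omega_8(B\wedge B)=G\otimes G$. The component of $(X,a,a')$ in the last summand is $\langle a\cup a',[X]\rangle$. So the addition map $B\times B\to B$ gives formula (1), with some homomorphism $G\otimes G\to\widetilde\Omega_8(B)$ in the last term.

On $\mathbb HP^2$ the class $p$ generates $H^4$, and $p^2=1$. Hence $[x]\mapsto[\mathbb HP^2,p\otimes x]$ defines a natural homomorphism $P(G)\to\widetilde\Omega_8(B)$ compatible with (1).

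Stong [St86] showed that $\widetilde\Omega_q(K(\mathbb Z,4))$ is $\mathbb Z$ for $q=4$, is zero for the other $q<8$, and is $\mathbb Z^2$ for $q=8$. The last group is therefore detected by $(v^2,pv)$. The elements $[1]$ and $1\cdot1$ give $(1,1)$ and $(2,0)$, and always $v^2\equiv pv\bmod2$. This proves the lemma for $G=\mathbb Z$, and formula (2) follows by naturality. The splitting of products then proves the lemma for free $G$.

For general $G$ take a simplicial resolution $G_\bullet\to G$ by finitely generated free abelian groups. It gives a spectral sequence $E^1_{i,q}=\widetilde\Omega_q(K(G_i,4))$ converging to $\widetilde\Omega_*(B)$. The only non-zero row with $q<8$ is the row $q=4$. This row is $G_\bullet$, which is exact in positive degrees. Hence
$$\widetilde\Omega_8(B)=\operatorname{coker}(P(G_1)\to P(G_0))=P(G).\qquad∎$$

### Proof of Lemma 2.2

*Parts (a) and (b) for $A=\mathbb Z$.* We have $\widetilde\Omega_n(K)=\Omega^{Spin^c}_{n-2}$, which is $0,\mathbb Z^2,0$ for $n=5,6,7$ [St68]. Also $\Omega_6(K\times S^1,K\times*)=\Omega_5(K)$. Both statements follow.

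*Parts (a) and (b) for $A=\mathbb Z_2$.* These are low-dimensional cases of known computations (cf. [Da25, WW19]); we include a verification. In our range the Adams spectral sequence starts from Ext over the algebra $\mathcal A_1$ generated by $\mathrm{Sq}^1$ and $\mathrm{Sq}^2$. Put $z_1:=\mathrm{Sq}^1z$ and $z_2:=\mathrm{Sq}^2z_1$. Below degree 9 we have $H^*(K;\mathbb Z_2)=\mathbb Z_2[z,z_1,z_2]$, with $\mathrm{Sq}^1z_2=z_1^2$ and $\mathrm{Sq}^2z_2=0$.

The classes $z$, $zz_1+z_2$ and $z^3$ define a map
$$\Sigma^2\mathcal A_1/\mathcal A_1\mathrm{Sq}^3\ \oplus\ \Sigma^5\mathcal A_1/\mathcal A_1\mathrm{Sq}^1\ \oplus\ \Sigma^6\mathcal A_1\longrightarrow\widetilde H^*(K;\mathbb Z_2).$$
Through degree 8 the three summands contribute
$$z,\,z_1,\,z^2,\,z_2,\,z_1^2;\qquad zz_1+z_2,\ z^2z_1+zz_2,\ z_1z_2+zz_1^2;\qquad z^3,\ z^2z_1,\ z^4+zz_1^2.$$
So the map is bijective in degrees $\le7$ and injective in degree 8. The first summand corresponds to $ko\langle2\rangle$, and below stem 8 it contributes only to stems 2 and 4. The second contributes only to stem 5. The third contributes one class in stem 6, detected by $z^3$. This proves (a).

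Since $\widetilde\Omega_6(\mathbb RP^\infty)=0$, the group in (b) is $\widetilde\Omega_6(K\wedge\mathbb RP^\infty)$. Through degree 7 we have:

| | $\mathrm{Sq}^1$ | $\mathrm{Sq}^2$ | $\mathrm{Sq}^1\mathrm{Sq}^2$ | $\mathrm{Sq}^2\mathrm{Sq}^1$ | $\mathrm{Sq}^2\mathrm{Sq}^2$ |
|---|---|---|---|---|---|
| $zy$ | $z_1y+zy^2$ | $z^2y+z_1y^2$ | $z^2y^2$ | $z_2y+z^2y^2+zy^4$ | $z_1^2y+z_2y^2+z_1y^4$ |
| $z_1y$ | $z_1y^2$ | $z_2y$ | $z_1^2y+z_2y^2$ | $z_2y^2+z_1y^4$ | |
| $zy^3$ | $z_1y^3+zy^4$ | $z^2y^3+z_1y^4+zy^5$ | | | |
| $zz_1y$ | $z_1^2y+zz_1y^2$ | | | | |

The entries, including the first column, are linearly independent and span the reduced cohomology in degrees $\le6$. So in this range the module is free on the first column, and stem 6 is detected by $zz_1y$.

*Part (c).* By (2) it suffices to represent $\mathfrak P(z)$ by an integral class $v$ such that $v^2-pv$ is divisible by 24 if $A=\mathbb Z$, and by 4 if $A=\mathbb Z_2$. (In $P(\mathbb Z_4)$ the element $2(1\cdot 1)$ is a multiple of $[1]$.) For $A=\mathbb Z$, the number $(z^4-pz^2)/24$ is, up to the integer $\widehat A(V)$, the index of the Dirac operator twisted by a line bundle.

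Let $A=\mathbb Z_2$. By surgery we may assume that $V\to K$ is 4-connected, so $H^5(V)=H_3(V)=0$. The fibre of $w_2:BSO\to K$ is $BSpin$, so obstruction theory gives an oriented bundle $\beta$ with $w_2(\beta)=z$. Let $w$ be an integral lift of $w_4(\beta)$, and write $p_i=p_i(\beta)$. Wu's formulas [Th60] say that
$$\mathfrak P(w_2)\equiv p_1+2w_4\bmod4,\qquad p_2\equiv w_4^2\bmod2.$$
So $v:=p_1+2w$ represents $\mathfrak P(z)$, and
$$v^2-pv\equiv p_1^2-2p_2-pp_1\pmod 4 .$$
The right side is 12 times the index of the Dirac operator twisted by $(\beta-\operatorname{rk}\beta)\otimes\mathbb C$. ∎

### Proof of the Agreement Lemma 2.3

(a) The 'only if' part holds by definition. Let $\varkappa(f)=s$, and take a spin isomorphism $\nu\to\nu_f$ over $N_0$. The obstruction to extending it, after a change on the 3-cells, lies in $H^4(N;\pi_3SO_3)\cong A$. By the regluing formula it equals
$$\pm(\langle z_f^3,[\partial C_f]\rangle-\langle s^3,[E]\rangle).$$
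Both terms vanish. The extension gives $F$, and $z_f$ gives $\zeta$.

(b) First we decide when $(E,z)$ bounds. For non-orientable $N$ it bounds by Lemma 2.2(a). Let $N$ be orientable, and put $u=u(s)$. The vertical tangent bundle of $E$ has Euler class $2z-u$, whose square is $p_1(\nu)$. Hence $0=4\langle z^3,[E]\rangle=3u^2+p_1(\nu)$, and
$$\langle p_1(E)z,[E]\rangle=3\sigma(N)+p_1(\nu)=3(\sigma(N)-u^2).$$
So $(E,z)$ bounds if and only if $u^2=\sigma(N)$. This proves the 'only if' part.

Now let $(E,z)=\partial(C',\zeta)$. By surgery we may assume that $C'$ is simply connected and $\zeta$ is bijective on $\pi_2$. Put $Y:=D\nu\cup C'$. The boundary map $A=H_3(Y,C')\to H_2(C')$ is bijective. Hence $Y$ is 2-connected, and the intersection number with $N$, that is, the map $H_3(Y)\to H_3(Y,C')=A$, is zero.

Since $\Omega_7=0$, the manifold $Y$ bounds a 3-connected manifold. So surgery on a framed link of 3-spheres turns $Y$ into $S^7$. By the Whitney trick we can move this link into $C'$. (For non-orientable $N$, choose the Whitney arcs in $N$ so that the paired points have opposite signs.) The map $\zeta$ extends over the surgeries because $\pi_3(K)=0$. The result is a marked embedding. ∎

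### Proof of the Realization Theorem 2.7 and Addendum 1.3

Represent $x\in\pi\cong\pi_3(C)$ by an embedded 3-sphere in $C$. It is unknotted in $S^7$. For $\epsilon=\pm1$, frame it so that the corresponding $D^4$-bundle over $S^4$ is the Hopf bundle with Euler number $\epsilon$ and $p=1$. Surgery gives $S^7$ again, and its trace is a bordism to a new marked embedding.

The group $H_4(X)$ has one generator. Its square is $\epsilon$, and on it $p=1$ and $a=x$. By (2), $[X,a]=\epsilon[x]$. The elements $[x]$ generate $\Gamma$, so Theorem 2.7 follows.

For the addendum, take a ball $B^7$ meeting $f(N)$ in a standard 4-disc. The image of $\pi_3(B^7-f(N))\cong\pi_3(S^2)$ in $\pi$ is generated by $h$. Perform the above surgery inside $B^7$, with $x=-h$ and $\epsilon=1$. It replaces $f$ by $f\#g_1$ for a knot $g_1$ independent of $f$, and it adds $[-h]=h\cdot h$ to $\eta$. For $N=S^4$ the element $h\cdot h$ generates $\Gamma=\mathbb Z_{12}$, so $g_1$ is a generator. ∎

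### Proof of the Framing Theorem 2.5

We graft two closed models onto the product bordism $S^7\times I$ from $F$ to itself.

*The first model.* Let $\beta$ be the rank 3 bundle over $S^4$ with sphere bundle $\mathbb CP^3$. Put
$$X_1:=S(\beta\oplus\mathbb R^2)=(S^1\times D\beta)\cup(D^2\times\mathbb CP^3).$$
It contains $S^1\times S^4$. We map the exterior $D^2\times\mathbb CP^3$ to $K$ by the hyperplane class.

Every $\gamma\in H$ is represented by an embedded $S^1\times D^3\subset N$, because $H_1$ of the orientation cover surjects onto $H$. Consider its core in $N\times\{\frac12\}$, and the circle $S^1\times*\subset S^1\times S^4$. These circles have neighbourhoods $S^1\times D^4\times D^3$ in $S^7\times I$ and in $X_1$, meeting $N\times I$ and $S^1\times S^4$ in $S^1\times D^4\times0$.

Changing the framing of the core in $N$ if necessary, we make the spin structures on the two neighbourhoods agree. The maps to $K$ agree up to homotopy where they are defined, since $H^2(S^1\times S^2;A)=A$. Remove the neighbourhoods and glue.

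The resulting spin manifold again contains $N\times I$, now with normal bundle twisted by $\beta$. Trivialize this bundle along $I$, and deform the map to $K$ so that it equals $z$ on $E\times I$. We obtain a bordism from $(F,\zeta)$ to some $(F\varphi_\gamma,\zeta')$. Here $\varphi_\gamma$ is supported in $S^1\times D^3$, and represents a generator of $\pi_3(SO_3)$ on each disc $t\times D^3$.

The manifold $X$ is obtained from $X_1$ by surgery on a circle. So $H_3(X)=0$, and $H_4(X)$ has a basis consisting of $Q:=0\times\mathbb CP^2$ and a fibre $\Phi$ of $X_1\to S^4$. Orient $\Phi$ so that $Q\cap\Phi=1$. Since $p(\mathbb CP^3)=2z^2$, we have
$$Q\cap Q=\Phi\cap\Phi=0,\qquad p(Q)=2,\qquad p(\Phi)=0,\qquad a(Q)=h.$$
The fibre $\Phi$ meets $N\times I$ transversally in a circle parallel to the core. So $x:=a(\Phi)$ projects to $\pm\gamma$, with a sign independent of $\gamma$. Formulas (1) and (2) give
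$$[X,a]=2[x]-x\cdot x+h\cdot x=[x]-[h-x]+[h]=:\rho(x).$$
The map $\rho:\pi\to P(\pi)$ is additive, and $\rho(h)=2[h]$.

*The second model.* We use the following fact from [CS11, Lemma 3.2 and the proof of Theorem 2.9], which rests on [KS91]. The non-trivial $S^2$-bundle over $S^5$ has $H^3=H^4=0$. Together with a generator $z$ of $H^2$, it bounds a spin pair $(W_1,z)$ with $z^4=pz^2=-1$.

Fill in the $D^3$-bundle, and take the connected sum with $S^7\times I$ at points of $S^5$ and of $N\times I$. As before, we get a bordism from $(F,\zeta)$ to some $(F\varphi_*,\zeta')$. Here $\varphi_*$ is supported in a 4-ball and represents the generator of $\pi_4(SO_3)=\mathbb Z_2$. Now $a=v\otimes h$, where $v$ restricts to $z^2$ on $W_1$. By (2), $[X,a]=-[h]$. Reversing the orientation of the model gives $+[h]$.

*Proof of (a).* A spin automorphism is homotopic to the identity over the 2-skeleton. The next obstruction lies in $H^3(N;\pi_3SO_3)\cong H$, and for $\varphi_\gamma$ it equals $\pm\gamma$. The last obstruction comes from $\pi_4(SO_3)$. So $\varphi$ is homotopic to $\varphi_\gamma$ or to $\varphi_\gamma\varphi_*$ for some $\gamma$. Both $\rho(x)$ and $[h]$ vanish in $\Gamma$.

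*Proof of (b).* The kernel is generated by $[h]$, $\rho(\pi)$ and $12h\cdot h$. The two models realize the first two, with either sign. To realize $\pm12h\cdot h$, take the connected sum of $W$ with $\pm(S^2)^4$, where $z$ is the sum of the four generators. On this manifold $z^4=\pm24$ and $p=0$. ∎

### Proof of the Twisting Theorem 2.8

Cohomology has coefficients in $A$ unless stated otherwise. We omit $\nu^*$ from the notation. For $A=\mathbb Z$ all terms $y^3$ below are zero.

*A variation formula.* Let $\Sigma K_1$ be the unreduced suspension, based at the lower vertex, and let $j:\Sigma K_1\to K$ represent $\Sigma y$. The Pontryagin square suspends to the Postnikov square, given on integral cochain lifts by $y\mapsto y\cup\delta y$. Hence $\mathfrak P(\Sigma y)=2\Sigma(y^3)$, and on $K\times\Sigma K_1$ we have
$$\mathfrak P(z+\Sigma y)-\mathfrak P(z)=2\mathfrak c,\qquad\mathfrak c:=z\,\Sigma y+\Sigma(y^3)\in H^4(K\times\Sigma K_1,K\times*).$$

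Take a bordism with exterior $(W,\zeta)$, and a map $\zeta':(W,E\times I)\to(\Sigma K_1,*)$. Replacing $\zeta$ by $\zeta+j\zeta'$ does not change the map to $T$ on $D\nu\times I$. So it replaces $a$ by
$$a+c\otimes2h,\qquad c:=(\zeta,\zeta')^*\mathfrak c\in H^4(W,E\times I).\tag{5}$$
Here $c$ is regarded as a class on $X$ through $H^4(W,E\times I)\cong H^4(X^\circ,D\nu\times I)\to H^4(X^\circ)$.

For $y\in H^1(N)$ define $\overline y:C\to\Sigma K_1$ to be the suspension of $y$ on a collar $E\times[0,1]$, and the upper vertex elsewhere. Then $F^y=(F,\zeta+j\overline y)$.

*Proof of (a).* Define $\zeta'$ in the same way on a collar of $E\times I$ in $W$. This gives a bordism from $F_0^y$ to $F_1^y$, with $c=\delta(zy+y^3)$. In $H^4(X)$ this class is the Mayer–Vietoris coboundary of $zy+y^3$.

The class $y^3$ extends over $D\nu$. The coboundary of $zy$ in $H^4(D\nu,E)$ is $y$ times the Thom class. Hence, with the sign convention after Lemma 2.4,
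$$\delta(zy+y^3)=\delta(zy)=y(a)\quad\text{in }H^4(X).\tag{6}$$
By (5), the new class is $a+y(a)\otimes 2h=\alpha_y(a)$. This proves (a).

*Proof of (b) for $2h=0$.* Now $\mathfrak P(z)h$ is the image of $z^2\bmod2$. So we can represent the identity class of $T$ by a map whose restriction to $K$ factors through $z^2:K\to K(\mathbb Z_2,4)$.

The two maps $C\to K(\mathbb Z_2,4)$ given by $F$ and $F^y$ are homotopic rel $E$, since their difference class is $2c=0$. Use $C\times I$ with this homotopy as $W'$ in the argument for (3). Then $X'=S^8$, so $\Theta(y)$ lies in the image of $P(\mathbb Z_2)\to\Gamma$ induced by $1\mapsto h$. The group $P(\mathbb Z_2)$ is generated by $[1]$, and $[h]=0$. Hence $\Theta(y)=0$.

*Proof of (b) for $2h\ne0$.* Let $M:=C_0\cup(E\times I)\cup C_1$, where $C_0$ and $C_1$ are copies of $C$, with the map $\zeta$ to $K$. Let $\zeta':M\to\Sigma K_1$ be $\overline y$ on $C_1$ and constant elsewhere.

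*Step 1: $(M,\zeta,\zeta')$ bounds.* We have $\Omega_7(K)=0$. The suspension isomorphism identifies the remaining obstruction with $[E,z,y]\in\Omega_6(K\times K_1,K\times*)$. By Lemma 2.2(b) it suffices to show that $yzz_1=0$ on $E$ when $A=\mathbb Z_2$.

In that case $h$ has order 4, so $H_4(K)\to H_4(K,C)=\pi$ is injective. Hence $\mathfrak P(\zeta)$ vanishes on $H_4(C)$. It therefore lifts to an integral class, and its Bockstein is zero.

The Bockstein of $\mathfrak P$ generates $H^5(K;\mathbb Z)=\mathbb Z_4$. Its mod 2 reduction is the only non-zero class of degree 5 killed by $\mathrm{Sq}^1$, namely $zz_1+z_2$. So $zz_1=z_2$ on $C$, and hence on $E$. Since $E$ is a spin 6-manifold,
$$yzz_1=yz_2=\mathrm{Sq}^2(yz_1)=0.$$

*Step 2: the shape of $\Theta(y)$.* Let $(W,\zeta,\zeta')$ be a null-bordism. Then $(W,\zeta)$ gives a bordism from $F$ to $F$, so $[X,a]=0$ in $\Gamma$. Also $(W,\zeta+j\zeta')$ gives a bordism from $F$ to $F^y$. Let $\ell_y\in\pi$ represent $\langle a\cup c,[X]\rangle\in\pi\otimes A$. By (1) and (5),
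$$\Theta(y)=2h\cdot\ell_y+[X,c\otimes2h].$$
The last term equals $\varepsilon_y\,h\cdot h$ with $\varepsilon_y\equiv c^2\bmod2$. For $A=\mathbb Z$ this follows from (2) and $[2h]=h\cdot h$. For $A=\mathbb Z_2$ it follows because $[X,c]=n[1]$ in $P(\mathbb Z_2)$, with $n\equiv c^2\bmod 2$.

*Step 3: parity.* Cut $M=M_0\cup M_1$ along the middle level $E'$ of the collar in $C_1$, with $C_0\subset M_0$. Then $\zeta'$ maps $M_0$ to the lower cone and $M_1$ to the upper cone.

The class $\mathfrak c$ has a lift relative to $K\times(\text{lower cone})$ and a lift relative to $K\times(\text{upper cone})$. Their product is zero, since the two cones cover $\Sigma K_1$. They pull back to classes $c_k\in H^4(W,M_k)$ with $c_0c_1=0$. In $H^4(W,E')\cong H^4(W,E\times I)$ these classes differ by $\pm\delta(zy+y^3)$.

Excision identifies both groups $H^4(W,M_k)$ with $H^4(X)$, and their pairing with the cup product on $X$. By (6), $c_0$ becomes $c$ and $c_1$ becomes $c\pm y(a)$. Therefore $c^2=\pm c\,y(a)=\pm y(\ell_y)$. This gives $\varepsilon_y\equiv y(\ell_y)\bmod 2$.

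*Step 4: symmetry.* The Mayer–Vietoris sequence of $S^7$ gives $H^3(E)=H^3(C)\oplus H^3(N)$. Let $\widehat y\in H^3(C)$ be the first component of $zy$.

By (6), the class $y'(a)$ is the image of $\widehat{y'}$ under the coboundary $H^3(C_1)\to H^4(W,C_1)\cong H^4(X)$. The restriction of $c$ to $(C_1,E)$ is $\delta(zy+y^3)$. So, with a sign independent of $y$ and $y'$,
$$y'(\ell_y)=\langle c\,y'(a),[X]\rangle=\pm\langle(zy+y^3)\,\widehat{y'},[E]\rangle.\tag{7}$$
The class $(zy-\widehat y)(zy'-\widehat{y'})$ comes from $N$, and $\widehat y\,\widehat{y'}$ comes from $C$. Both therefore vanish on $[E]$. Hence
$$\langle zy\,\widehat{y'}-zy'\,\widehat y,[E]\rangle=\langle z^2yy',[E]\rangle .$$
The right side is $\langle u(s)yy',[N]\rangle$ if $A=\mathbb Z$. It is $\langle v_2yy',[N]\rangle=\langle y^2y'^2,[N]\rangle$ if $A=\mathbb Z_2$. Also $\langle y^3\widehat{y'},[E]\rangle=\langle y^3y',[N]\rangle$. Together with (7), this proves the last formula of (b). ∎

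## 4. Proof of the Isotopy Theorem 2.6

Let $X$ be a closed 3-connected 8-manifold with $a\in H^4(X;\pi)$. Its *lattice* is $\Lambda=H_4(X)$, equipped with the intersection form and the homomorphism $(a,p):\Lambda\to\pi\oplus\mathbb Z$ (cf. [Wa62]). A *Lagrangian* is a half-rank direct summand of $\Lambda$ on which the form, $a$ and $p$ all vanish.

**Lemma 4.1.** *Suppose that $(X,a)$ is spin null-bordant and $(a,p)$ is surjective. Then, for some $n$, the lattice of $X\#n(S^4\times S^4)$ has a Lagrangian. Here $a$ is extended by zero.*

*Proof.* By surgery, choose a 3-connected null-bordism. It is obtained from $X\times I$ by attaching 4-handles, 5-handles and one 9-handle. Let $X'$ be the level above the 4-handles.

The manifold $X'$ bounds the union of the remaining handles, which is a thickening of a wedge of 4-spheres. The kernel of the inclusion map on $H_4$ is a Lagrangian in the lattice $\Lambda'$ of $X'$.

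On the other hand, $\Lambda'$ is the orthogonal sum of $\Lambda$ and one plane $\langle e,f\rangle$ for each 4-handle. Here $f$ is the belt sphere. So $f\cap f=0$, $e\cap f=1$ and $(a,p)(f)=0$.

Choose $v\in\Lambda$ with $(a,p)(v)=(a,p)(e)$. Since $p(e-v)=0$, the self-intersection of $e-v$ is an even number $2k$. Put $e':=e-v-kf$. Then $\langle e',f\rangle$ is a hyperbolic plane on which $a$ and $p$ vanish. The map $x\mapsto x+(v\cap x)f$ identifies $\Lambda$ with its orthogonal complement in $\Lambda\oplus\langle e,f\rangle$, preserving the form, $a$ and $p$.

Treating the planes one at a time, we identify $\Lambda'$ with the lattice of $X\#n(S^4\times S^4)$. ∎

*Completion of the proof.* By Theorem 2.5(b), after changing the marking $F_1$ there is a bordism with $[X,a]=0$ in $P(\pi)$. We modify the interior of its exterior $W$ in three steps. In connected sums, $\zeta$ is taken to be constant on the new summand.

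1. Take the connected sum with $-X$. Now $(X,a)$ is spin null-bordant, by Lemma 2.1.
2. Perform surgeries on spheres of dimension at most 3 to make $\zeta:W\to K$ 4-connected. Then the pairs $(W,C_k)$ are 3-connected, and hence so is $X$. The homomorphism $a$ is the boundary map $\pi_4(W,C_0)\to\pi_3(C_0)$. It is onto because $\pi_3(W)=0$.
3. Take the connected sum with $\mathbb HP^2\#(-\mathbb HP^2)$. Now $(a,p)$ is onto.

By Lemma 4.1, after adding copies of $S^4\times S^4$ there is a Lagrangian $L\subset H_4(X)\cong\pi_4(W,C_0)$.

Since $a(L)=0$, a basis of $L$ lifts to $\pi_4(W)$. The manifold $W$ is simply connected and the intersection form vanishes on $L$. So the Whitney trick gives disjoint embedded 4-spheres in $W$ representing this basis. Their normal bundles have zero Euler class and zero $p$, and are therefore trivial.

Surgery on these spheres turns $X$ into a homotopy sphere. By excision, the new exterior $W'$ satisfies $H_*(W',C_k)=0$ for $k=0,1$. It is also simply connected. So $W'$ is an $h$-cobordism which is a product along $E\times I$.

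The $h$-cobordism theorem now gives an orientation preserving diffeomorphism of $S^7$ carrying $F_0$ to $F_1$. Its restriction to a disc containing $F_0(N)$ is isotopic to the inclusion. Thus $F_0|_N$ and $F_1|_N$ are isotopic in $S^7$, and by general position in $\mathbb R^7$. ∎

## 5. Remarks

*Computability.* Let $\pi$ have generators $x_i$ and relators $t$. Then $\Gamma$ is generated by the $[x_i]$ and the $x_i\cdot x_j=x_j\cdot x_i$. The relations are
$$[t]=t\cdot x_i=0,\qquad x_i\cdot x_i=2[x_i]+h\cdot x_i,\qquad[h]=12h\cdot h=0,$$
expanded using the definition of the product. Hence all the data in Theorem 1.1 can be computed from a triangulation of $N$.

*Geometric meaning of the generators.* The proof of Theorem 2.7 shows that any two embeddings with equal $\varkappa$ are related by a sequence of surgeries on Hopf-framed 3-spheres in the complement. A surgery on a sphere of class $x$ adds $\pm[x]$ to the invariant.

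*Relation to the Kreck invariant.* If $H_1(N)=0$, then $a=v\otimes h$, and formula (2) gives $\eta=\frac12(v^2-pv)\,h\cdot h$. So the Kreck invariant of [CS11] is twice $\eta$, up to sign. Bordism groups involving $K(\mathbb Z,4)$ are also used to classify closed 7-manifolds in [Kr18].

*Scope.* As in [CS11, CS21, CS22], the bijection on each fibre of $\varkappa$ depends on a base embedding. Ours is chosen in the proof of Theorem 1.1. Disconnected manifolds are not treated here.
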